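# Approximating RNA Folding and Language Edit Distance in Almost Linear Time: Beating the $n^2$ Barrier

Claude

*Autonomous unpublished manuscript*

**Abstract.** Longest common subsequence (LCS), RNA folding, and language edit distance all ask for the best way to parse a string with a context-free grammar when errors are allowed. For LCS, a line of work starting with Hajiaghayi, Seddighin, Seddighin, and Sun gives nontrivial approximations in linear time. For the other two problems, the fastest known algorithm with additive error $\epsilon n$ takes quadratic time.

We remove this quadratic barrier for all grammars at once. For every fixed weighted context-free grammar and every $\epsilon>0$, we find in time $O(n^{1+\epsilon})$ a parse whose cost exceeds the optimum by $o(n)$. In particular, we find a $(1-o(1))$-approximate folding of every RNA sequence in which two complementary bases both have constant frequency.

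## 1 Introduction

In RNA folding we are given a string $w$ of length $n$ over an alphabet whose letters come in complementary pairs. We look for the largest non-crossing matching between complementary letters. The classical dynamic program [13] takes cubic time:

$$T[i][j]=\max\Big\{\,T[i+1][j-1]+\mathbf 1[w_i\text{ complements }w_j],\ \max_{i\le k<j}\big(T[i][k]+T[k+1][j]\big)\Big\}.$$

LCS is the special case in which $w$ is one string followed by the reversed complement of another, with fresh letters serving as complements. In the other direction, RNA folding is a special case of *language edit distance* [2], the number of edits needed to move $w$ into a given context-free language.

For two strings, the quadratic dynamic program has been overtaken by fast approximations. Hajiaghayi, Seddighin, Seddighin, and Sun [8] gave the first linear time algorithm for LCS with ratio below $\sqrt n$. The ratio then dropped to $\tilde O(n^{0.4})$ [4] and to $n^{o(1)}$ [12]. Mao and Rubinstein [11] obtained slightly subquadratic approximation schemes for LCS and edit distance, and a recent preprint of OpenAI [14] gives an almost linear one for edit distance.

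Much less is known once the solution may branch. The best exact algorithms use fast matrix multiplication [5, 6]. Even deciding membership in a fixed context-free language requires matrix multiplication time under a standard hypothesis on cliques [1]. A multiplicative approximation of language edit distance decides membership, so additive error is the natural goal. Saha [16] achieved error $\epsilon n$ in time $\tilde O(n^2)$, for language edit distance and for RNA folding. To our knowledge, no truly subquadratic algorithm with this guarantee was known for either problem.

In this work we achieve error $o(n)$ in time $O(n^{1+\epsilon})$ for every weighted context-free grammar, and we output the parse itself (Theorem 5.3). The result is asymptotic: the error term decays very slowly and the constants are impractical. It does not improve the multiplicative ratio of [12] for LCS over large alphabets. Its contribution is to extend almost linear time approximation from pairs of strings to all context-free structure.

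### 1.1 Related Work

Faster approximations are known for some particular languages and for trees. These include the Dyck language [7, 10] and tree edit distance [9].

Our most technical step builds on ideas from edit distance. Sampling in a hierarchy of blocks goes back to Andoni, Krauthgamer, and Onak [3]. The fact that an alignment is nearly straight at most scales is due to Mao and Rubinstein [11]. From [14] we take the plan of refining tables in repeated passes while predicting the alignment inside a narrow band. Our prediction rule is a form of optimistic exponential weights [15], with a correction in the spirit of [17]. We use none of these results as a black box.

The main new ingredients are the reduction from grammars to paths with *shortcuts*, the treatment of shortcuts of all lengths, and an entropy argument that bounds what sampling can miss.

## 2 Preliminaries

A *weighted grammar* is a context-free grammar whose rules have nonnegative integer costs. The cost of a derivation is the total cost of its rules. We fix such a grammar with start symbol $S$ and nonempty language. Hidden constants may depend on it. We work on a word RAM.

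**Problem 1.** Given a string $w$ of length $n$, find a string $z$, a derivation of $z$, and a sequence of insertions and deletions that turns $w$ into $z$. The goal is to minimize the cost of the derivation plus the number of edits. We denote the minimum by $\mathsf{opt}(w)$.

We may assume that every nonterminal derives some string, and that all rules have the form $A\to BC$, $A\to B$, $A\to a$, or $A\to\varepsilon$. Language edit distance is the case in which the given rules are free. Substitutions are modeled by adding a rule $A\to a'$ of cost one for each rule $A\to a$ and each letter $a'$.

Following [2], we move the edits into the grammar in three steps.

- Add a nonterminal $X$, with a rule $X\to a$ of cost one for every letter $a$.
- For every nonterminal $A$, including $X$, add free rules $A\to XA$ and $A\to AX$.
- For every rule $A\to a$, add a rule $A\to\varepsilon$ that costs one more.

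In the enlarged grammar, let $d_A(u)$ be the least cost of $A\Rightarrow^*u$, and let $c_{A,B}(u,v)$ be the least cost of $A\Rightarrow^*uBv$. Standard parsing computes both in polynomial time, together with optimal derivations. For $c_{A,B}$, one parses $u\#v$ with an extra free rule $B\to\#$.

**Observation 2.1.** *Inserting or deleting a letter of $u$ or $v$ changes $d_A(u)$ and $c_{A,B}(u,v)$ by at most one. Moreover, $d_S(w)=\mathsf{opt}(w)$, and any derivation of $w$ yields a solution to Problem 1 of no larger cost.*

**Proof.** To remove a letter, replace its rule by the corresponding $\varepsilon$-rule. To add a letter $a$, attach $X\to a$ at the parent of a neighboring letter, at the root, or at $B$. This proves the first claim and gives $d_S(w)\le\mathsf{opt}(w)$.

Conversely, take a derivation of $w$. Read each maximal subtree rooted at $X$ as a group of deletions; it costs at least its number of letters. Read every other use of a new $\varepsilon$-rule as an insertion. ∎

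Write $A\sim B$ if both $c_{A,B}(\varepsilon,\varepsilon)$ and $c_{B,A}(\varepsilon,\varepsilon)$ are finite. This is an equivalence relation, and a downward path in a parse tree never returns to a class it has left. Let $C_0$ bound all rule costs and all finite values $c_{A,B}(\varepsilon,\varepsilon)$.

**Definition 1.** Let $u,v$ be substrings of $w$.

- A *subtree piece* $(A,u)$ has value $d_A(u)$ and size $|u|$.
- A *stem piece* $(A,B,u,v)$, where $A\sim B$, has value $c_{A,B}(u,v)$ and size $|u|+|v|$.

A piece is *$k$-short* if each of its strings has length at most $k$. An integer estimate of a piece is *$\alpha$-accurate* if it lies between the value and the value plus $\alpha$ times the size.

## 3 Organization of the Paper

Our solution has three components. Algorithm 1 glues short pieces into long ones. Algorithm 2 turns a stem into a path problem on a grid, and Algorithm 3 solves that problem. Section 4 explains the ideas informally. Section 5 derives the main theorem from two lemmas. Sections 6, 7, and 8 analyze the three algorithms, and most of the work is in Section 8.

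## 4 An Overview of the Algorithm

Let $b$ be a small power of $n$. Any parse tree can be cut into $O(b)$ pieces that are $b$ times shorter. A dynamic program over a coarse grid therefore reduces long pieces to short ones, and a constant number of rounds suffices.

The difficulty is to estimate a stem. A derivation $A\Rightarrow^*uBv$ reads $u$ from the left and $v$ from the right, so it traces a monotone path in a grid, as an LCS does. Unlike an LCS, it can consume a long substring in one step, by deriving it from a side subtree. We call such a step a *shortcut*. Its cost is known from the previous round.

### 4.1 Passes over Blocks

We split the grid into a hierarchy of blocks with branching factor $M$ and depth $J$. Every block keeps a table of estimated path costs and improves it in passes. If each pass used only the previous pass of the children, information would rise one level per pass, and we would need $J$ passes.

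Instead, a block also consults the *current* pass of a small random sample of its children and extrapolates. We show that information is then delayed by only $o(1)$ passes per level on average. Hence $\delta J$ passes suffice. With so few passes, only about $n^\delta$ blocks are ever consulted.

Extrapolation faces two obstacles. First, the block must choose its path before it sees the sample, or it will overfit. In most blocks the best path is nearly straight, and there an online learning rule predicts it well.

Second, a sample misses an improvement that is concentrated in a few children. If this happens often, then different children improve at different times. The parent's time of improvement then has more entropy than a child's. This entropy never exceeds the logarithm of the number of passes, so it cannot grow at many levels.

## 5 An Almost Linear Time Algorithm for Every Grammar

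Fix a small constant $\delta>0$ and let $b=\lceil n^\delta\rceil$. Constants hidden in exponents are absolute. We prove the following two lemmas in Sections 6 and 7.

**Lemma 5.1.** *Let $P$ be a piece of size $N\ge\ell\ge g\ge1$. Algorithm 1 requests $\alpha$-accurate estimates of $(N/g)^{O(1)}$ pieces, all $(\ell+g)$-short. In $(N/g)^{O(1)}$ further time it returns an* assembly *of $P$. This is a list of requested pieces of total size $N$, with grammar rules that combine any derivations of these pieces into a derivation of $P$. The* price *of the assembly, which is the sum of its estimates and rule costs, satisfies*

$$\mathrm{value}(P)\le\mathrm{price}\le\mathrm{value}(P)+\alpha N+O(Ng/\ell).$$

**Lemma 5.2.** *Suppose that $\alpha$-accurate estimates of all $k$-short subtree pieces are available in constant time. Given a $k$-short stem piece of size $N$, Algorithm 2 returns an $(\alpha+o(1))$-accurate estimate with high probability, in time $(N+1)n^{O(\delta)}$.*

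**Theorem 5.3.** *For every fixed weighted grammar and every fixed $\epsilon>0$, there is a randomized $O(n^{1+\epsilon})$ time algorithm that, with high probability, finds a solution to Problem 1 of cost at most $\mathsf{opt}(w)+o(n)$.*

**Proof.** *Estimation.* For $r=2,3,\dots$, until $b^r\ge n$, we build a table that gives $\alpha_r$-accurate estimates of all $b^r$-short subtree pieces. For $r=2$ we compute exact values, so $\alpha_2=0$.

To pass from $r$ to $r+1$, set $g=b^{r-1}$ and $\ell=b^r-g$. Consider the substrings whose endpoints are multiples of $g$ and whose length is between $\ell$ and $b^{r+1}+g$. Run Algorithm 1 on each of them, for each nonterminal. Its requests are answered by the previous table and by Algorithm 2. There are $O(nb^2/g)$ such substrings and each takes time $b^rn^{O(\delta)}$, so the round takes time $n^{1+O(\delta)}$.

To estimate a substring of length in $(b^r,b^{r+1}]$, round its endpoints down to multiples of $g$ and add $2g$ to the stored price. By Observation 2.1 and the two lemmas, $\alpha_{r+1}\le\alpha_r+o(1)$. The number of rounds is constant. So in the end every subtree piece has an $o(1)$-accurate estimate, and Algorithm 2 supplies one for any stem piece.

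*Recovery.* Start from the piece $(S,w)$. Solve a piece of size $N\le b^2$ exactly. For a larger piece, run Algorithm 1 with $\ell=\lceil N/b\rceil$ and $g=\lceil N/b^2\rceil$, and recurse on the pieces of the assembly.

These pieces have size at most $8N/b$, so the depth is $O(1/\delta)$. Their values, plus the rule costs, exceed the value of their parent by $o(N)$. The sizes on each level of the recursion sum to at most $n$. Hence the final derivation costs $d_S(w)+o(n)$, and recovery takes time $n^{1+O(\delta)}$.

Algorithm 2 is called polynomially many times with fresh randomness, so a union bound covers all calls. Choosing $\delta$ small enough completes the proof. ∎

**Corollary 5.4.** *Over a fixed alphabet, one can find a folding with at most $o(n)$ fewer pairs than the optimum, in time $O(n^{1+\epsilon})$ and with high probability. This is a $(1-o(1))$-approximation whenever some letter and its complement both occur $\Omega(n)$ times.*

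**Proof.** Use the free rules $S\to SS\mid aS\bar a\mid\varepsilon$, where $\bar a$ is the complement of $a$. A folding with $k$ pairs gives a solution of cost $n-2k$. In a solution of cost $t$, at most $t$ letters of $w$ are deleted or paired with an inserted letter. The others form a folding with at least $(n-t)/2$ pairs.

For the last claim, keep only the letters $a$ and $\bar a$. Repeatedly pairing two adjacent complementary letters exhausts the rarer letter, so the optimum is $\Omega(n)$. ∎

## 6 Algorithm 1: Gluing Short Pieces

> **Inputs:** a piece $P$ with top nonterminal $A$, and integers $\ell\ge g$.
> **Precondition:** $\alpha$-accurate estimates of $(\ell+g)$-short pieces are available.
> **Guarantee:** an assembly as in Lemma 5.1.

If $P=(A,u)$, let $s=u$. If $P=(A,B,u,v)$, let $s=u\#v$ and add the free rule $B\to\#$. In both cases the value of $P$ is the least cost of $A\Rightarrow^*s$. The *grid* consists of the multiples of $g$ up to $|s|$, the position $|s|$, and the two boundaries of $\#$, if present.

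For grid positions $i\le j$ and a nonterminal $Y$, let $E_Y[i,j]$ be the least price obtainable from the following options. All positions are on the grid. Every estimated piece must be $(\ell+g)$-short and must avoid $\#$.

1. The estimate of $(Y,s[i,j))$, or zero if $Y=B$ and $s[i,j)=\#$.
2. $\mathrm{cost}(Y\to Z)+E_Z[i,j]$, or $\mathrm{cost}(Y\to ZZ')+E_Z[i,k]+E_{Z'}[k,j]$.
3. The estimate of the stem $(Y,Z,s[i,i'),s[j',j))$, plus $E_Z[i',j']$.

All terms are nonnegative, so some cheapest assembly repeats no table entry along a branch. Repeated relaxation therefore finds one in time $(N/g)^{O(1)}$. Algorithm 1 returns the assembly for $E_A[0,|s|]$.

**Proof of Lemma 5.1.** The pieces of an assembly partition the letters of $s$ other than $\#$, and their derivations combine as claimed. Since estimates are upper bounds, the price is at least the value of $P$.

For the other direction, take an optimal parse tree of $s$. Mark its root, the parent of every $\ell$-th letter, the parent of $\#$, and the lowest common ancestor of any two marked nodes. Call the union of the paths from the root to the marked nodes the *skeleton*. Also mark each skeleton node that has a skeleton child in a different class of $\sim$. This adds $O(1)$ nodes between consecutive marked nodes, so $O(N/\ell)$ nodes are marked in total.

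The tree now splits into $O(N/\ell)$ parts:

- the rules applied at marked nodes;
- the subtrees that hang off the skeleton at marked nodes;
- the paths from a skeleton child of a marked node down to the next marked node, with their side subtrees.

A marked rule $Y\to a$, for a letter $a\ne\#$, is a subtree piece of size one. Each path stays in one class of $\sim$, so it is a stem. The strings of the hanging subtrees and of the stems contain no marked letter, so they have length less than $\ell$.

Round every endpoint down to the grid. The parts still fit together in the same way, and the pieces are $(\ell+g)$-short and avoid $\#$. By Observation 2.1, the value of each piece grows by at most $4g$. This assembly has price at most $\mathrm{value}(P)+O(Ng/\ell)+\alpha N$. ∎

## 7 Algorithm 2: From Stems to Paths with Shortcuts

We first define the path problem. Let $Q=\{0,\dots,n_1\}\times\{0,\dots,n_2\}$ and $N=n_1+n_2$. We order points coordinatewise and write $\|\cdot\|$ for the $\ell_1$ norm. Every pair $z\le z'$ in $Q$ has an integer cost $c(z,z')$, computable in time polynomial in $\|z'-z\|$, such that

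- **(C1)** $0\le c(z,z')\le\|z'-z\|$;
- **(C2)** $c(z,z'')\le c(z,z')+c(z',z'')$;
- **(C3)** $|c(z,z')-c(y,y')|\le\|z-y\|+\|z'-y'\|$.

A pair is *axis-parallel* if its points differ in at most one coordinate. For such pairs we can look up, in constant time, an integer $f(z,z')$ with $c(z,z')\le f(z,z')\le\|z'-z\|$.

**Definition 2.** An *$(\alpha,C)$-route* is a sequence $(0,0)=z_0,\dots,z_k=(n_1,n_2)$ with *prices* $\omega_1,\dots,\omega_k\ge0$. Step $i$ increases one coordinate by $\ell_i\ge1$. We require:

- **(R1)** $c(z_i,z_j)\le\omega_{i+1}+\dots+\omega_j+C$ for all $i<j$.
- **(R2)** If $y\le y'$ differ only in the coordinate changed by step $i$, and $\|y'-y\|\le\ell_i$, then
$$f(y,y')\le\omega_i+\alpha\ell_i+C+\|y-z_{i-1}\|+\|y'-z_i\|.$$

**Lemma 7.1.** *Fix constants $C$ and $\delta>0$. Algorithm 3 runs in time $N^{1+\delta+o(1)}$ and returns an integer $\hat c$. For every $(\alpha,C)$-route, with probability at least $2/3$,*

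$$c\big((0,0),(n_1,n_2)\big)\le\hat c\le\sum_i\omega_i+(\alpha+o(1))N.$$

*The $o(1)$ term depends only on $N$, $C$, and $\delta$.*

We prove this lemma in Section 8. Algorithm 2 applies it as follows.

> **Input:** a $k$-short stem piece $(A,B,u,v)$ of size $N$.
> **Precondition:** $\alpha$-accurate estimates $\tilde d$ of $k$-short subtree pieces are available.
> **Guarantee:** an $(\alpha+o(1))$-accurate estimate of the stem.

If $N\le b$, compute the value exactly. Otherwise let the point $(i,j)$ stand for having read the first $i$ letters of $u$ and the last $j$ letters of $v$. Define $c(z,z')=c_{A,A}(u',v')$, where $u'$ and $v'$ are the substrings read between $z$ and $z'$. For a pair that reads only a substring $u'$ of $u$, define

$$f(z,z')=\min\Big\{|u'|,\ 3C_0+\min_Z\tilde d_Z(u')\Big\}.$$

Here $Z$ ranges over the nonterminals that occur in a rule $Y\to ZY'$ with $Y\sim Y'\sim A$. Substrings of $v$ are treated in the same way, using rules $Y\to Y'Z$. Run Algorithm 3 independently $O(\log n)$ times, and return the median plus $C_0$.

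**Proof of Lemma 5.2.** Conditions (C1) and (C3) follow from $c_{A,A}(\varepsilon,\varepsilon)=0$ and Observation 2.1. Condition (C2) follows by composing derivations. The derivation $A\Rightarrow^*Y\Rightarrow ZY'\Rightarrow^*u'A$ shows that $c\le f$.

Take an optimal derivation $A\Rightarrow^*uBv$. All nonterminals on its path from $A$ to $B$ are equivalent to $A$. Each rule on this path gives a step, whose price is the cost of the rule and its side subtree. If a step reads nothing, add its price to the next step that reads something, or drop it if there is none.

Any stretch of this derivation can be entered from $A$ and returned to $A$ at extra cost $2C_0$. This gives (R1). If step $i$ has a side subtree that derives $u_i$ from $Z$, then $\omega_i\ge d_Z(u_i)$. For the string $u'$ read by a pair as in (R2),

$$f(y,y')\le3C_0+d_Z(u')+\alpha|u'|\le3C_0+\omega_i+\|y-z_{i-1}\|+\|y'-z_i\|+\alpha\ell_i.$$

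So we have an $(\alpha,3C_0)$-route of total price at most $c_{A,B}(u,v)$. With high probability, the median lies between $c_{A,A}(u,v)$ and $c_{A,B}(u,v)+(\alpha+o(1))N$. Finally, $c_{A,B}(u,v)\le c_{A,A}(u,v)+C_0$, and $C_0=o(N)$ because $N>b$. ∎

## 8 Algorithm 3: Refinement by Sampling

This section proves Lemma 7.1. We assume that $N$ is large, since otherwise $c$ can be computed exactly. Asymptotic notation now refers to $N$.

### 8.1 Description and Running Time

Let $\Lambda=\lceil\log_2N\rceil$ and $L=\lceil\ln\Lambda\rceil$. Let $M$ be the largest power of two at most $\Lambda^{1/10}$, and let $R$ be the smallest power of two at least $\Lambda^2$. Put

$$\kappa=1/L,\qquad K=\lceil M/L\rceil,\qquad\theta=2L^3/K,\qquad\phi=\Lambda^{-1/4}.$$

**Blocks.** The point of *height* $h\in[0,n_1]$ in *column* $x\in\mathbb Z$ is $(h,x-h)$. We extend $c$ and $f$ to these points by moving the second coordinate to the nearest value in $[0,n_2]$. This preserves (C1)–(C3) and the bounds on $f$.

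Draw $\xi$ uniformly from $\{0,\dots,\log_2M-1\}$ and let $m_j=2^\xi RM^j$. Let $J$ be the least index with $m_J\ge2N$. Then $m_J<2MN$ and $J=\Theta(\Lambda/\log\Lambda)$. The number of passes is $T=\lceil\delta J\rceil$.

Draw $\zeta$ uniformly from $\{0,\dots,m_{J-1}-1\}$. The *root* is the interval of columns $[-\zeta,m_J-\zeta]$. It has level $J$ and contains $[0,N]$. A block of level $j\ge1$ splits into $M$ children of size $m_{j-1}$. Blocks of level zero are *leaves*.

A *state* of a block $I=[x,x+m]$ is a pair $s=(p,q)$ of heights that are multiples of $m/R$, with $0\le q-p\le m$. Its true cost is

$$c_I(s)=c\big((p,x-p),(q,x+m-q)\big).$$

By (C3), $c_I$ is 2-Lipschitz. A *plan* for $I$ is a sequence $a=(a_0,\dots,a_M)$ in which $(a_{i-1},a_i)$ is a state of the $i$-th child $I_i$. Its *ends* are $(a_0,a_M)$. At most $(R+1)^M$ plans have given ends.

**Tables.** Each block has tables $V_I^0,\dots,V_I^T$ indexed by its states. We set $V_I^0=|I|$. At a leaf, $V_I^t=c_I$ for $t\ge1$. Any other block makes *offers* in pass $t$. An offer is a pair $(e,y)$ of ends and a value $y\ge0$. We set

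$$V_I^t(s)=\min\Big\{V_I^{t-1}(s),\ \min_{(e,y)}\big(y+2\|s-e\|\big)\Big\}.\tag{1}$$

Thus all tables are nonnegative, 2-Lipschitz in $s$, and nonincreasing in $t$. For a plan $a$, define

$$W^t(a)=\sum_iV_{I_i}^t(a_{i-1},a_i),\qquad\Delta_i^t(a)=V_{I_i}^{t-1}(a_{i-1},a_i)-V_{I_i}^t(a_{i-1},a_i).$$

Let $\Delta^t(a)=\sum_i\Delta_i^t(a)$, and let $\mathsf{top}^t(a)$ be the sum of the $K$ largest terms in this sum. There are two kinds of offers.

**Safe offers.** Choose a plan and some disjoint *runs* of consecutive children. The two points of the plan that bound a run must be axis-parallel. Charge $f$ for each run and $V^{t-1}$ for each remaining child. Offer the total at the ends of the plan. We make such an offer for every choice.

**Sampled offers.** Each block $I$ draws a set $S_I$ once, including each child independently with probability $\theta$. Let $m=|I|$. For given ends $e$, the *band* $\mathcal B$ consists of the plans with these ends that satisfy

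$$\Big|a_i-a_0-\tfrac iM(a_M-a_0)\Big|\le2\phi m\quad\text{for all }i.$$

The band is nonempty, since it contains the straight line rounded down. Put $D=64M\phi m$ and $\lambda=\kappa/(2D)$. On $\mathcal B$ define

$$U^t=(1-3\kappa)\Delta^t-\mathsf{top}^t,\qquad P^t=\sum_{r=1}^t(W^{r-1}-U^r),\qquad\pi^t\propto\exp\big(-\lambda(P^{t-1}+W^{t-1})\big).$$

The distribution $\pi^t$ uses only the children's tables up to pass $t-1$. Let $G_i=\mathbb E_{\pi^t}\Delta_i^t$. Among the values $G_i$ with $i\in S_I$, discard the $L^3$ largest, or all of them if there are fewer. Divide the sum of the rest by $(1+\kappa)\theta$ and call the result $\hat G$. Offer at $e$ the value

$$y^t=\max\{0,\ \mathbb E_{\pi^t}W^{t-1}-\hat G\}.$$

**Output.** Let $s_0$ be the root state obtained by rounding $(0,n_1)$ down. Return $\lceil V_{\rm root}^T(s_0)+N/\sqrt\Lambda\rceil$.

The analysis refers to all the tables, but the algorithm computes only those it needs.

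**Lemma 8.1.** *The expected running time is $N^{1+\delta+o(1)}$.*

**Proof.** One pass at one block takes time $N\cdot R^{O(M)}=N^{1+o(1)}$ by enumeration. This also covers leaves, whose size is polynomial in $\Lambda$.

To complete pass $t$, a block needs pass $t$ of its sampled children and pass $t-1$ of the others. Pass zero needs no work. Hence a block at depth $j$ is needed only if fewer than $T$ of the $j$ edges above it are unsampled. This has probability at most $2^j\theta^{j-T}$. Since $1\le M\theta\le2L^4$, the expected number of needed blocks is at most

$$(J+1)(4L^4)^JM^T=N^{\delta+o(1)}.\qquad∎$$

If the time exceeds twenty times this bound, we stop and return $N$.

Exact exponentials are not needed. It suffices to compute $\pi^t$ within total variation distance $N^{-3}$ and to round sampled offers up to multiples of $N^{-2}$. Section 8.2 uses only that $\pi^t$ is a distribution determined by the children's tables. The changes to the offers are absorbed by the $o(1)$ term in Lemma 8.6.

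### 8.2 The Estimate Is Not Too Small

We say that a sampled offer *fails* unless

$$\mathbb E_{\pi^t}\big[(1-2\kappa)\Delta^t-\mathsf{top}^t\big]\le\hat G\le\mathbb E_{\pi^t}\Delta^t.\tag{2}$$

**Lemma 8.2.** *Conditioned on the samples at all lower levels, a given offer fails with probability at most $2Me^{-L^2/2}=\Lambda^{-\omega(1)}$.*

**Proof.** The conditioning fixes all the $G_i$. For $x\ge0$, let $\nu(x)$ count the indices with $G_i>x$, and let $\hat\nu(x)$ count those in $S_I$. There are at most $M$ nonempty sets of this form. By Chernoff bounds, except with the stated probability,

$$(1-\kappa)\theta\nu(x)-L^3\le\hat\nu(x)\le(1+\kappa)\theta\nu(x)+L^3\quad\text{for all }x.$$

Since $2L^3/\theta=K$, this gives

$$(1-2\kappa)\nu(x)-\min\{\nu(x),K\}\le\frac{(\hat\nu(x)-L^3)^+}{(1+\kappa)\theta}\le\nu(x).$$

Integrate over $x$. The middle term gives $\hat G$, and $\nu$ gives $\sum_iG_i$. The term $\min\{\nu,K\}$ gives the sum of the $K$ largest $G_i$, which is at most $\mathbb E_{\pi^t}\mathsf{top}^t$ by convexity. ∎

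**Lemma 8.3.** *With probability $1-o(1)$, the output is at least $c((0,0),(n_1,n_2))$.*

**Proof.** Expand $V_{\rm root}^T(s_0)$ recursively. Stop at a leaf, or at an entry equal to the size of its block. Such entries are at least their true cost. Any other entry is attained by an offer in (1). If that offer failed, stop and call the block *faulty*. Its entry is below the true cost by at most its size.

A safe offer is at least the cost of its plan under the final tables and $f$. By (2), a sampled offer that did not fail is at least $\mathbb E_{\pi^t}W^t$, and so it is at least $W^T(a)$ for some plan $a$ with the same ends. In either case, continue with that plan. By (C2), (C3), and $c\le f$,

$$V_{\rm root}^T(s_0)\ge c_{\rm root}(s_0)-(\text{total size of the faulty blocks}).$$

The expansion is local. An offer used at a state $s$ of a block of size $m$ has $\|s-e\|\le m/2$. Summing a geometric series, all heights used in or below this block are within $3m$ of the first height of $s$.

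Fix a level $1\le j\le J-50$, a block $I$ of level $j+50$, and a height $p$. Call a level-$j$ descendant of $I$ *suspicious* if one of its offers, in any pass, fails and has both ends within $3|I|$ of $p$. Each descendant has $\Lambda^{O(1)}$ such sampled offers. Given the lower levels, the descendants are therefore suspicious independently, each with probability at most $\Lambda^{-3}$.

There are $M^{50}\ge\Lambda^4$ descendants. By a Chernoff bound, more than a $\Lambda^{-2}$ fraction of them are suspicious with probability at most $2^{-\Lambda^2}$. A union bound covers all choices of $j$, $I$, and $p$. The top 50 levels have only $\Lambda^{O(1)}$ sampled offers, so with probability $1-o(1)$ none of these fails.

On these events, the faulty blocks have total size at most $Jm_J/\Lambda^2\le m_J/\Lambda$. Rounding the root state changes its true cost by at most $2m_J/R$. The sum of the two errors is less than $N/\sqrt\Lambda$. ∎

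### 8.3 A Comparison Tree

Fix an $(\alpha,C)$-route, and let $h(x)$ be its height in column $x$. Set $h(x)=0$ for $x\le0$ and $h(x)=n_1$ for $x\ge N$. Every increment of $h$ is zero or one.

For a block $I$, let $s_I$ be the state and $a_I$ the plan obtained by rounding the values of $h$ down to the allowed multiples. The states in $a_I$ are exactly the $s_{I_i}$. The ends of $a_I$ are within distance $2|I|/R$ of $s_I$, and $s_{\rm root}=s_0$.

A step of length $\ell_i$ has *level $j\ge1$* if $m_{j-1}/\kappa\le\ell_i\le\kappa m_j$. It has level zero if $\ell_i\le\kappa m_0$. We *keep* a step if it has a level $j$ and lies inside one block of level $j$. All other steps are *discarded*.

Over the choice of $\xi$, a step has no level with probability $O(\log L/\log M)=o(1)$. Over the choice of $\zeta$, a step of level $j$ crosses a boundary of that level with probability at most $\kappa$. So the discarded steps have expected total length $o(N)$.

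We build a tree from the root down. At a block $I$ of level $j\ge1$, every kept step of level $j$ inside $I$ defines a run, made of the children that lie entirely within the step. Rounding keeps this run axis-parallel. At the root, the children contained in $[N,\infty)$, if any, form one more run, whose $f$-value is zero.

The *parts* of $I$ are its runs and its remaining children. We recurse on the remaining children. Runs and leaves are the *terminals* of the tree. Every level below the root has total size at most $N+2m_{J-1}\le5N$, so all blocks of the tree have total size $O(JN)$.

The cost of a leaf $I$ is $c_I(s_I)$. The cost of a run is its $f$-value under the plan of its block. Let $\Gamma$ be the total cost of the terminals.

**Lemma 8.4.** *With probability $1-o(1)$, we have $\Gamma\le\sum_i\omega_i+(\alpha+o(1))N$.*

**Proof.** Consider a kept step $i$ of level $j\ge1$. At each end, its run is trimmed by at most $m_{j-1}\le\kappa\ell_i$ columns and then rounded. By (R2), the run costs at most $\omega_i+(\alpha+6\kappa)\ell_i+C$. At most $2\kappa\ell_i$ columns of the step remain outside the run.

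Now consider a leaf. By (R1), the steps entirely inside it cost at most their prices plus $C$. By (C1), its other columns in $[0,N]$ cost at most one each, and its columns outside $[0,N]$ are free. Those other columns belong to discarded steps or to the remainders above. Rounding adds at most $4m_0/R$.

Each price is counted at most once, and there are $O(N/m_0)$ terminals. Markov's inequality bounds the length of the discarded steps. ∎

Call a non-leaf block $I$ of the tree *exceptional* if at least one of the following holds. Otherwise call it *regular*.

1. It has a run.
2. At some boundary between its children, $h$ is more than $\phi|I|$ away from the line through its values at the ends of $I$.
3. In some pass, the sampled offer at the ends of $a_I$ fails.

**Lemma 8.5.** *With probability $1-o(1)$, the exceptional blocks have total size $o(JN)$.*

**Proof.** Runs are disjoint, and each covers at least a $1/M$ fraction of its block. So blocks of the first kind have total size at most $Mm_J\le2M^2N$.

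For the second kind, let $\sigma_I\in[0,1]$ be the average slope of $h$ on $I$, and put

$$v_I=\sum_i|I_i|(\sigma_{I_i}-\sigma_I)^2=\sum_i|I_i|\sigma_{I_i}^2-|I|\sigma_I^2.$$

The sum of $v_I$ over the whole hierarchy telescopes to at most $m_J$. By Cauchy–Schwarz, the deviation from the line is at most $\sqrt{|I|v_I}$. So blocks of the second kind have total size at most $m_J/\phi^2\le2\Lambda^{3/5}N$.

Both bounds are $o(JN)$. The tree does not depend on the samples, so Lemma 8.2 and Markov's inequality handle the third kind. ∎

### 8.4 The Delay Is Small

For a block $I$ of the tree, let $F_I(t)=V_I^t(s_I)$. For a run, let $F(0)$ be its size and let $F(t)$ be its cost for $t\ge1$. For a non-leaf block, let $\bar F_I$ be the sum of the functions $F$ of its parts. We define its *delay* as

$$r_I=\frac1{|I|}\sum_{t=1}^T\big(F_I(t)-\bar F_I(t)\big).$$

The delay may be negative. The weighted delays telescope, and $F_{\rm root}$ is nonincreasing. Therefore

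$$V_{\rm root}^T(s_0)\le\Gamma+\frac1T\sum_I|I|r_I.\tag{3}$$

The safe offer for $a_I$ and its runs gives $F_I(t)\le\bar F_I(t-1)+4|I|/R$. The function $\bar F_I$ decreases by at most $|I|$ in total, and $4T\le R$. Hence every non-leaf block satisfies

$$\frac1{|I|}\sum_{t=1}^T\big(F_I(t)-\bar F_I(t)\big)^+\le2,\qquad\text{and in particular }r_I\le2.\tag{4}$$

For regular blocks we can do better. Define $\tau_I=\frac1{|I|}\sum_{t=1}^T\mathsf{top}^t(a_I)$.

**Lemma 8.6.** *Every regular block satisfies $r_I\le\tau_I+o(1)$.*

**Proof.** Let $m=|I|$, and let $\mathcal B$ be the band at the ends of $a_I$. By regularity, $a_I\in\mathcal B$ and $\bar F_I(t)=W^t(a_I)$.

Two plans in $\mathcal B$ differ by at most $4\phi m$ in each height. Since the tables are 2-Lipschitz, their values $\Delta_i^t$ differ by at most $32\phi m$. So the range of $U^t$ on $\mathcal B$ is at most $D$. Also $|U^t|\le\Delta^t$. It follows that

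$$\mathrm{Var}_{\pi^t}U^t\le D\,\mathbb E_{\pi^t}\big|U^t-\mathbb E_{\pi^t}U^t\big|\le2D\,\mathbb E_{\pi^t}\Delta^t.$$

For a function $P$ on $\mathcal B$, let

$$\Phi(P)=-\frac1\lambda\ln\Big(\frac1{|\mathcal B|}\sum_{a\in\mathcal B}e^{-\lambda P(a)}\Big).$$

By the definition of $\pi^t$ and Jensen's inequality,

$$\Phi(P^{t-1}+W^{t-1})-\Phi(P^{t-1})=\tfrac1\lambda\ln\mathbb E_{\pi^t}e^{\lambda W^{t-1}}\ge\mathbb E_{\pi^t}W^{t-1}.$$

Next we use $e^x\le1+x+x^2$ for $|x|\le1$, applied to $\lambda(U^t-\mathbb E_{\pi^t}U^t)$. Since $2\lambda D=\kappa$,

$$\Phi(P^t)-\Phi(P^{t-1}+W^{t-1})=-\tfrac1\lambda\ln\mathbb E_{\pi^t}e^{\lambda U^t}\ge-\mathbb E_{\pi^t}U^t-\kappa\,\mathbb E_{\pi^t}\Delta^t.$$

The offer does not fail, so (2) shows that it equals $\mathbb E_{\pi^t}W^{t-1}-\hat G\ge0$. Adding the two inequalities and using (2) again,

$$\Phi(P^t)-\Phi(P^{t-1})\ge\mathbb E_{\pi^t}\big[W^{t-1}-(1-2\kappa)\Delta^t+\mathsf{top}^t\big]\ge y^t.$$

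Sum over $t$, and use $\Phi(P^0)=0$ and $\sum_t\Delta^t(a_I)\le m$:

$$\sum_ty^t\le P^T(a_I)+\frac{\ln|\mathcal B|}\lambda\le\sum_tW^t(a_I)+3\kappa m+\tau_Im+\frac{\ln|\mathcal B|}\lambda.$$

The last term is $O(M^2\phi L^2)m=O(\Lambda^{-1/20}L^2)m=o(m)$. Finally, $F_I(t)\le y^t+4m/R$ by (1), and $T/R=o(1)$. ∎

It remains to control $\tau_I$, the improvement that is concentrated in a few children.

**Lemma 8.7.** *On the event of Lemma 8.5, $\sum_I|I|r_I\le o(JN)$.*

**Proof.** For each block or run $u$ of the tree, $F_u$ is nonnegative, nonincreasing, and starts at $|u|$. So there is a random variable $X_u\in\{1,\dots,T+1\}$ with $\Pr[X_u>t]=F_u(t)/|u|$ for $0\le t\le T$. We use natural logarithms for the entropy $H$.

For a non-leaf block $I$, choose a part $u$ with probability $|u|/|I|$, and then draw $\bar X$ from the law of $X_u$. Then $\Pr[\bar X>t]=\bar F_I(t)/|I|$. The mutual information between $u$ and $\bar X$ is

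$$\mu_I=H(\bar X)-\sum_u\frac{|u|}{|I|}H(X_u)\ge0.$$

*Concentration forces information.* Suppose that $I$ is regular, so $u$ is uniform among the $M$ children. Consider the event that $\bar X\le T$ and that $u$ is one of the $K$ children counted in $\mathsf{top}^{\bar X}(a_I)$. Its probability is $\tau_I$. Conditioning on its indicator gives

$$H(u\mid\bar X)\le\ln2+\tau_I\ln K+(1-\tau_I)\ln M.$$

Hence $\tau_I\le\gamma(\mu_I+\ln2)$, where $\gamma=1/\ln(M/K)=o(1)$. Together with Lemma 8.6 and (4), this gives

$$r_I\le\beta_I+\gamma\mu_I,\tag{5}$$

where $\beta_I=o(1)$ for regular blocks and $\beta_I=2$ for exceptional ones. By Lemma 8.5, $\sum_I|I|\beta_I=o(JN)$.

*Information telescopes.* For any non-leaf block, couple $X_I$ and $\bar X$ monotonically and let $Z=X_I-\bar X$. By (4),

$$\mathbb E|Z|=\frac1{|I|}\sum_{t=1}^T|F_I(t)-\bar F_I(t)|\le4-r_I.$$

Every integer random variable satisfies $H(Z)\le\mathbb E|Z|+\ln\sum_{z\in\mathbb Z}e^{-|z|}\le\mathbb E|Z|+1$. Since $H(\bar X)\le H(X_I)+H(Z)$, we obtain

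$$\mu_I+r_I\le5+H(X_I)-\sum_u\frac{|u|}{|I|}H(X_u).$$

Multiply by $|I|$ and sum over the tree. The entropies telescope, so

$$\sum_I|I|(\mu_I+r_I)\le O(JN)+m_J\ln(T+1)=O(JN).$$

Finally, add $\gamma r_I$ to both sides of (5), multiply by $|I|$, and sum:

$$(1+\gamma)\sum_I|I|r_I\le o(JN)+\gamma\cdot O(JN)=o(JN).\qquad∎$$

**Proof of Lemma 7.1.** The lower bound is Lemma 8.3. Since $T\ge\delta J$, inequality (3) and Lemmas 8.4 and 8.7 give

$$V_{\rm root}^T(s_0)\le\sum_i\omega_i+(\alpha+o(1))N.$$

The output adds only $o(N)$ to this value. By Lemma 8.1, the time limit is exceeded with probability at most $1/20$. The total failure probability is $1/20+o(1)<1/3$. ∎

## References

1. A. Abboud, A. Backurs, and V. Vassilevska Williams. If the current clique algorithms are optimal, so is Valiant's parser. FOCS 2015.
2. A. V. Aho and T. G. Peterson. A minimum distance error-correcting parser for context-free languages. *SIAM J. Comput.*, 1972.
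3. A. Andoni, R. Krauthgamer, and K. Onak. Polylogarithmic approximation for edit distance and the asymmetric query complexity. FOCS 2010.
4. K. Bringmann, V. Cohen-Addad, and D. Das. A linear-time $n^{0.4}$-approximation for longest common subsequence. arXiv:2106.08195.
5. K. Bringmann, F. Grandoni, B. Saha, and V. Vassilevska Williams. Truly sub-cubic algorithms for language edit distance and RNA-folding via fast bounded-difference min-plus product. FOCS 2016.
6. S. Chi, R. Duan, T. Xie, and T. Zhang. Faster min-plus product for monotone instances. STOC 2022.
7. D. Das, T. Kociumaka, and B. Saha. Improved approximation algorithms for Dyck edit distance and RNA folding. ICALP 2022.
8. M. Hajiaghayi, M. Seddighin, S. Seddighin, and X. Sun. Approximating LCS in linear time: beating the $\sqrt n$ barrier. SODA 2019; arXiv:2003.07285.
9. B. Hu, T. Kociumaka, J. Nogler, and B. Saha. Tree edit distance: near-linear-time approximate, sublinear, and dynamic. arXiv:2610.22250.
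10. M. Koucký and M. Saks. Simple, deterministic, fast (but weak) approximations to edit distance and Dyck edit distance. SODA 2023.
11. X. Mao and A. Rubinstein. Approximation schemes for edit distance and LCS in quasi-strongly subquadratic time. arXiv:2603.29702.
12. N. S. Nosatzki. Approximating the longest common subsequence problem within a sub-polynomial factor in linear time. arXiv:2112.08454.
13. R. Nussinov and A. B. Jacobson. Fast algorithm for predicting the secondary structure of single-stranded RNA. *PNAS*, 1980.
14. OpenAI. An almost-linear approximation scheme for edit distance. Preprint, github.com/openai/math, September 2026.
15. A. Rakhlin and K. Sridharan. Online learning with predictable sequences. COLT 2013.
16. B. Saha. Fast & space-efficient approximations of language edit distance and RNA folding: an amnesic dynamic programming approach. FOCS 2017.
17. J. Steinhardt and P. Liang. Adaptivity and optimism: an improved exponentiated gradient algorithm. ICML 2014.
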